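\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bzero}{\mathbf{0}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}
\newcommand{\bSigma}{\boldsymbol{\Sigma}}
\newcommand{\bPi}{\boldsymbol{\Pi}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
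\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}

\title{A Trust Region Method for Solving Systems of Real Quadratic Equations Under a Nearly Optimal Spectral Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent Using a linearly constrained curvature step similar to that of LC-TRACE~\cite{NR}, we give a randomized trust region algorithm for the system $\bx^T\bA_i\bx=\tr\bA_i$, $i=1,\dots,m$, where the $\bA_i$ are orthonormal symmetric matrices. We prove that a real solution exists, and that the algorithm converges to one at a linear rate, whenever $\|\sum_i\bA_i^2\|\le c_0/\log^2(m+1)$ for an absolute constant $c_0$. The earlier criterion of Barvinok and Rudelson~\cite{BR} requires this norm to be $\mathcal{O}(1/m)$ and has a non-constructive proof. Our condition is optimal up to the logarithmic factor, and it allows $n/\log^2 n$ equations in $n$ variables in place of $\sqrt n$.
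\end{abstract}

\section{Introduction}

Systems of real quadratic equations arise in distance geometry, phase retrieval, quantum marginal problems and quadratically constrained optimization. In all of these areas, a standard approach is to solve a semidefinite relaxation and then try to recover a vector from the resulting matrix. It is therefore important to know when the recovery can be done without any error.\\

In general, deciding whether such a system has a solution is NP-Hard, and most positive results restrict the number $m$ of equations. For two or three equations there are classical convexity theorems \cite{Dines,Polyak}. For fixed $m$, solvability can be decided in polynomial time \cite{Bar93,GP}, which also settles the complexity of trust region sub-problems with a fixed number of quadratic constraints \cite{Bienstock}. For larger $m$, a feasible relaxation has a solution of rank at most $\sqrt{2m}$ \cite{Bar95,Pataki}, and lower ranks are available if errors are allowed \cite{SYZ,Bar14}. Topological criteria for exact solvability \cite{AL} are phrased through the inertia of all linear combinations of the forms. For Gaussian random systems, efficient algorithms are given in \cite{MS1,MS2}.\\

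A deterministic criterion that is easy to check for any $m$ was found by Barvinok and Rudelson \cite{BR}. After a change of variables supplied by the relaxation, the system reads $\bx^T\bA_i\bx=\tr\bA_i$ with orthonormal matrices $\bA_i$. They showed that a solution exists when $\|\sum_i\bA_i^2\|\le\eta_0/m$, where $\eta_0>0$ is an absolute constant. Since this norm is at least $m/n$, the criterion applies to at most $\mathcal{O}(\sqrt n)$ equations in $n$ variables. Its proof shows that a certain Fourier integral is nonzero, and gives no procedure for finding the solution. This leaves two questions: \textit{how large can the threshold be, and can a solution be computed efficiently up to that threshold?} We are not aware of a later improvement of the bound $\eta_0/m$.\\

Our approach to these questions is related to an idea from constrained non-convex optimization. To reach second order stationary points, Nouiehed and Razaviyayn \cite{NR} combine a trust region method with a step in which linear constraints neutralize the first order term, so that all of the guaranteed progress comes from curvature. We use a similar step for $m$ quadratic functions at once. The resulting algorithm, which we call LC-WALK, converges to an exact solution whenever
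\[
\Big\|\sum_{i=1}^m\bA_i^2\Big\|\le\frac{c_0}{\log^2(m+1)},
\]
and it reaches accuracy $\epsilon$ in $\mathcal{O}(\log(n/\epsilon))$ iterations of polynomial cost. There are unsolvable systems with arbitrarily large $m$ for which the norm equals $3/2$. Hence the threshold is determined up to a factor $\mathcal{O}(\log^2m)$, whereas the previous gap was a factor of order $m$. We do not know whether the logarithms can be removed.\\

Two other ideas in the algorithm have a history. Random walks whose covariance is chosen by a semidefinite program, or restricted by linear constraints, come from discrepancy theory \cite{Bansal,LM}. Building a solution from orthogonal increments selected by the Hessian is the principle of Hessian descent \cite{Subag,MS1}, which was developed for random functions. Our systems are deterministic, and our main task is to show that the linear constraints never remove the curvature that the next step needs.\\

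Section~\ref{sec:def} introduces the normal form of the system and the spectral quantity above. Section~\ref{sec:known} recalls what is known about solvability. LC-WALK is presented and analyzed in Section~\ref{sec:alg}, and Section~\ref{sec:rank} applies it to low rank solutions of semidefinite programs.

\section{Normal Form and Load Definitions}\label{sec:def}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. The Frobenius and nuclear norms are $\|\cdot\|_F$ and $\|\cdot\|_*$, and $\sigma_{min}$ is the smallest singular value. Given symmetric matrices $\bQ_i$ and scalars $\beta_i$, consider the system
\begin{equation}\label{eq:general}
\bx^T\bQ_i\bx=\beta_i,\qquad i=1,\dots,m,
\end{equation}
and its relaxation
\begin{equation}\label{eq:sdp}
\tr(\bQ_i\bZ)=\beta_i,\qquad i=1,\dots,m,\qquad \bZ\succeq\bzero .
\end{equation}
If \eqref{eq:sdp} is infeasible, so is \eqref{eq:general}. Otherwise, let $\bZ=\bT\bT^T$ be a solution. Substituting $\bx=\bT\bu$ in \eqref{eq:general} gives a system in which each right-hand side is the trace of the corresponding matrix $\bT^T\bQ_i\bT$. Such a system depends only on the span of its matrices. As in \cite{BR}, we therefore study the \textit{normal form}
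\begin{equation}\label{eq:normal}
\bx^T\bA_i\bx=\tr\bA_i,\qquad i=1,\dots,m,
\end{equation}
where $\bx\in\R^n$ and the symmetric matrices $\bA_i$ satisfy $\tr(\bA_i\bA_j)=\delta_{ij}$. Let $\cL$ be their span. For $\by\in\R^m$, $\bx\in\R^n$ and symmetric $\bZ$, define
\[
\bA(\by)\triangleq\sum_{i=1}^m y_i\bA_i,\qquad
\cA(\bZ)\triangleq\big(\tr(\bA_i\bZ)\big)_{i=1}^m,\qquad
\bJ(\bx)\triangleq[\bA_1\bx,\dots,\bA_m\bx]\in\R^{n\times m}.
\]
Orthonormality gives $\|\bA(\by)\|_F=\|\by\|$ and $\|\cA(\bZ)\|\le\|\bZ\|_F$. With $\bq(\bx)\triangleq\cA(\bx\bx^T)$ and $\balpha\triangleq\cA(\bI)$, system \eqref{eq:normal} becomes $\bq(\bx)=\balpha$.

\begin{definition}
\textbf{Load:} The load of $\cL$ is $\omega(\cL)\triangleq\|\bS\|$, where $\bS\triangleq\sum_{i=1}^m\bA_i^2$.
\end{definition}

An orthogonal change of basis leaves $\bS$ unchanged, so the load depends only on $\cL$. It also has the following elementary properties.

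\begin{lemma}\label{lem:load}
We have $\tr\bS=m$ and $\omega(\cL)\ge m/n$. Moreover, for all $\bv\in\R^n$ and $\by\in\R^m$,
\[
\|\bJ(\bv)\|_F\le\sqrt{\omega(\cL)}\,\|\bv\|\qquad\text{and}\qquad\|\bA(\by)\|\le\sqrt{\omega(\cL)}\,\|\by\|.
\]
\end{lemma}
\begin{proof}
Each $\bA_i^2$ has trace one, which gives the first two claims. The other two follow from $\|\bJ(\bv)\|_F^2=\bv^T\bS\bv$ and $\bA(\by)\bv=\bJ(\bv)\by$.
\end{proof}

\begin{remark}
The load can be read as the largest number of equations per variable, over all directions. It equals $m/n$ when every $\sqrt n\,\bA_i$ is an orthogonal matrix. It equals $1/K$ when the $\bA_i$ act on disjoint blocks of $K$ variables and have eigenvalues $\pm1/\sqrt K$ there. Thus a load of order $1/\log^2m$ allows forms of rank $\mathcal{O}(\log^2m)$. By Lemma~\ref{lem:load}, a load of order $1/m$ forces every nonzero member of $\cL$ to have rank $\Omega(m)$.
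\end{remark}

\begin{remark}\label{rem:lower}
No solvability threshold can reach $3/2$. The space of all symmetric $2\times2$ matrices has $\bS=\frac32\bI$, and its normal form is the unsolvable equation $\bx\bx^T=\bI$. Direct sums of copies of this space give an unsolvable system of load $3/2$ for every $m$ divisible by three.
\end{remark}

\section{Deciding solvability of real quadratic systems}\label{sec:known}

The equations $x_1^2=\dots=x_n^2=1$ and $(\mathbf{a}^T\bx)^2=0$ encode the partition problem, so deciding \eqref{eq:general} is NP-Hard. The algorithm of \cite{GP} decides it in $n^{\mathcal{O}(m)}$ arithmetic operations, which is polynomial only for bounded $m$. For growing $m$ one looks for sufficient conditions, and the closest result to ours is the following.

\begin{theorem}[Barvinok and Rudelson \cite{BR}]\label{thm:BR}
There is an absolute constant $\eta_0>0$ such that, for $m\ge3$, system \eqref{eq:normal} has a solution whenever $\omega(\cL)\le\eta_0/m$.
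\end{theorem}

A rough calculation, which we use only as motivation, suggests that $1/m$ is also the limit of a plain Newton analysis. A standard Gaussian vector has a residual of size about $\sqrt{m}$, so the Newton correction $\bd$ has length about $\sqrt m$. The neglected term satisfies $\|\bq(\bd)\|\le\sqrt{\omega(\cL)}\|\bd\|^2$, and this bound is below the residual only if $m\,\omega(\cL)$ is small. In the next section we reverse the roles of the two terms: the linear term is set to zero and the quadratic term reduces the residual. Our proofs do not use Theorem~\ref{thm:BR}.

\section{A Trust Region Algorithm for Solving Systems of Real Quadratic Equations}\label{sec:alg}

We first recall a related step of \cite{NR}. We then explain how ours differs for a system of equations, state the algorithm, and give its guarantees.

\subsection{Background on Second-Order-LC-TRACE}

LC-TRACE \cite{NR} extends the trust region method TRACE \cite{CRS} to the minimization of a smooth function $f$ over a polyhedron $\mathcal{P}$. It keeps the linear constraints inside the sub-problem and tests each trial step before accepting it. Once first order progress is exhausted at $\bx$, its second order version moves along a solution of
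\begin{equation}\label{eq:psi}
\min_{\bd}\ \bd^T\nabla^2f(\bx)\bd\quad\text{s.t.}\quad \bx+\bd\in\mathcal{P},\quad\|\bd\|\le1,\quad\langle\nabla f(\bx),\bd\rangle\le0 .
\end{equation}
The last constraint prevents the first order term from interfering, so the guaranteed decrease is determined by the curvature that survives the linear constraints. For a quadratic map the same principle is exact. Since $\bq(\bx+\bd)=\bq(\bx)+2\bJ(\bx)^T\bd+\bq(\bd)$,
\begin{equation}\label{eq:additive}
\bJ(\bx)^T\bd=\bzero\quad\Longrightarrow\quad\bq(\bx+\bd)=\bq(\bx)+\bq(\bd).
\end{equation}

\subsection{Difference Between LC-WALK and Second-Order-LC-TRACE}

The first difference is that we must steer $m$ quantities, and asking $\bq(\bd)$ to equal a given target $\bt$ is as hard as the original problem. We therefore choose the covariance of a random step. Let $\bP(\bx)$ be the orthogonal projector onto $\{\bd:\bJ(\bx)^T\bd=\bzero\}$. For a trust region parameter $s>0$, our sub-problem is the convex program
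\begin{equation}\label{eq:sub}
\min_{\bSigma}\ \tfrac12\|\cA(\bSigma)-\bt\|^2\quad\text{s.t.}\quad\bzero\preceq\bSigma\preceq s\,\bP(\bx).
\end{equation}
A Gaussian step $\bd\sim N(\bzero,\bSigma)$ satisfies the linear constraints in \eqref{eq:additive} and has $\E\,\bq(\bd)=\cA(\bSigma)$. The sampling error is passed to the next iteration. We measure an error $\br\in\R^m$ by $\|\bA(\br)\|$, which can be far smaller than $\|\br\|$.\\

The second difference is more serious. In \eqref{eq:psi}, a lack of curvature is a reason to stop, while for us it would be a failure. A small load does not exclude it. For example, take variables $u_{jl},v_{jl}$ with $1\le j,l\le K$, and the $K+1$ forms
\[
\sum_{j=1}^Ku_{j1}^2\qquad\text{and}\qquad\sum_{l=1}^Ku_{jl}v_{jl},\quad j=1,\dots,K.
\]
Their span has load $3/(2K)$. At the point where every $v_{j1}$ is one and all other variables are zero, the linear constraints freeze every $u_{j1}$. No admissible step can change the first form. To show that the iterates avoid such points, we introduce the seminorm
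\begin{equation}\label{eq:N}
\cN(\bx)\triangleq\max\big\{\|\bA\,\bJ(\bx)\|_*\ :\ \bA\in\cL,\ \|\bA\|_*\le1\big\}.
\end{equation}
If $\cN(\bx)$ is small and $\bJ(\bx)$ is well conditioned, then every member of $\cL$ keeps most of its nuclear norm under the linear constraints (Lemma~\ref{lem:sub}). We show that $\cN$ is small on Gaussian vectors (Lemma~\ref{lem:N}). Because it is a seminorm, it then stays small on their sum. The algorithm never evaluates $\cN$.

\subsection{Description of LC-WALK}

LC-WALK is given in Algorithm~\ref{alg:walk}. It uses the trust region parameters $s_k\triangleq2^{-15-k}$ for $k\ge1$, and keeps $\bq(\bx_k)$ close to $(1-s_k)\balpha$. The first step is an isotropic Gaussian vector that makes $\bJ$ well conditioned. Each later iteration solves \eqref{eq:sub}, draws trial steps until one is accepted, and halves the trust region parameter.

The sub-problem is solved approximately by $256n$ steps of projected gradient descent with unit step size, started at $\bSigma=\bzero$. To project a symmetric matrix $\bM$ onto the feasible set of \eqref{eq:sub}, one clips the eigenvalues of $\bP(\bx)\bM\bP(\bx)$ to $[0,s]$.

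\begin{algorithm}
\caption{LC-WALK}\label{alg:walk}
\textbf{Require:} orthonormal symmetric matrices $\bA_1,\dots,\bA_m$.

\hrulefill
\begin{algorithmic}[1]
\State Draw $\bd_0\sim N(\bzero,(1-s_1)\bI)$ repeatedly until \label{step:init}
\Statex \qquad $\|\bd_0\|^2\le8n$,\quad $\sigma_{min}(\bJ(\bd_0))\ge3/4$,\quad and\quad $\|\bA((1-s_1)\balpha-\bq(\bd_0))\|\le s_1/4$.
\State set $\bx_1\gets\bd_0$
\For{$k=1,2,\ldots$}
\State set $\bt_k\gets(1-s_{k+1})\balpha-\bq(\bx_k)$
\State Compute $\bSigma_k$ by projected gradient descent on \eqref{eq:sub} with $(\bx,s,\bt)=(\bx_k,s_k,\bt_k)$.
\If{$\|\cA(\bSigma_k)-\bt_k\|>s_k/16$}\label{step:fail}
\State \textbf{return} failure
\EndIf
\State Draw $\bd_k\sim N(\bzero,\bSigma_k)$ repeatedly until \label{step:accept}\hfill(Acceptance)
\Statex \qquad\qquad $\|\bd_k\|^2\le8ns_k$,\quad $\|\bJ(\bd_k)\|\le16\sqrt{s_k}$,\quad and\quad $\|\bA(\bt_k-\bq(\bd_k))\|\le s_k/8$.
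\State set $\bx_{k+1}\gets\bx_k+\bd_k$
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Convergence of LC-WALK to an Exact Solution}

Our only assumption concerns the load.

\begin{assumption}\label{asm}
The load satisfies $\omega(\cL)\le c_0/\log^2(m+1)$, where $c_0>0$ is the absolute constant fixed in Appendix~\ref{app:conv}.
\end{assumption}

\begin{theorem}\label{thm:conv}
Under Assumption~\ref{asm}, system \eqref{eq:normal} has a real solution. More precisely, with probability at least $9/10$, LC-WALK never returns failure and its iterates converge to a solution $\bx^*$ with $\sigma_{min}(\bJ(\bx^*))\ge1/2$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:conv}.
\end{proof}

Since $\bJ(\bx^*)$ has rank $m$, the solution is nonzero, and the solution set near it is a smooth manifold of dimension $n-m$. In particular, traceless forms satisfying Assumption~\ref{asm} have a nontrivial common zero.

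For the running time we work in real arithmetic. A Gaussian sample has unit cost, and an eigendecomposition of an $n\times n$ symmetric matrix costs $\mathcal{O}(n^3)$.

\begin{theorem}\label{thm:rate}
Under Assumption~\ref{asm}, on the event of Theorem~\ref{thm:conv} we have, for all $k\ge1$,
\[
\|\bq(\bx_k)-\balpha\|\le2\sqrt n\,s_k\qquad\text{and}\qquad\|\bx_k-\bx^*\|\le10\sqrt{ns_k}.
\]
Each iteration takes $\mathcal{O}(n^4)$ operations in expectation. Hence, for $\epsilon\in(0,1/2)$, LC-WALK finds with probability at least $9/10$ a point within distance $\epsilon$ of an exact solution, in expected time $\mathcal{O}(n^4\log(n/\epsilon))$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:rate}.
\end{proof}

We now return to the general system \eqref{eq:general}, whose load need not be small.

\section{LC-WALK for Low Rank Solutions of Semidefinite Programs}\label{sec:rank}

Running LC-WALK on $R$ copies of the variables divides the load by $R$. This gives a rank bound for every feasible semidefinite system.

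\begin{theorem}\label{thm:rank}
Let $\bZ=\bT\bT^T$ solve \eqref{eq:sdp}. Suppose that the span of $\bT^T\bQ_1\bT,\dots,\bT^T\bQ_m\bT$ is nonzero, and let $\omega$ be its load. Then \eqref{eq:sdp} has a solution of rank at most
\[
R\triangleq\big\lceil\omega\log^2(m+1)/c_0\big\rceil .
\]
It is obtained by applying LC-WALK to $R$ copies of the variables. In particular, if $R=1$ then \eqref{eq:general} is solvable.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:rank}.
\end{proof}

This improves on the rank $\sqrt{2m}$ of \cite{Bar95,Pataki} when $\omega$ is much smaller than $\sqrt m/\log^2m$. The theorem also applies to optimization, because the values of the objective and of the inequality constraints at an optimal $\bZ$ can be recorded as equations. If $R=1$ there, the semidefinite relaxation of the homogeneous quadratic program is exact.

It is often easier to compute the load of the original matrices than the load after the change of variables. The two are related through the condition number.

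\begin{corollary}\label{cor:cond}
Let $\bZ\succ\bzero$ have condition number $\kappa$. If $\kappa^2\omega(\cL)\le c_0/\log^2(m+1)$, then $\bq(\bx)=\cA(\bZ)$ for some $\bx\in\R^n$.
\end{corollary}
\begin{proof}
See Appendix~\ref{app:rank}.
\end{proof}

\begin{remark}
As an illustration, consider $N$ qubits and the Pauli strings of weight at most $0.18N$, including the identity. There are $m\le2^{0.97N}$ of them. Write each one as a real symmetric matrix of order $2^{N+1}$ in the usual way. These matrices are orthogonal to each other and square to $\bI$, so their span has load $m/2^{N+1}$. By Corollary~\ref{cor:cond}, for large $N$, every density matrix with condition number at most $2^{0.01N}$ has exactly the same marginals as some pure state on all sets of at most $0.18N$ qubits. Theorem~\ref{thm:BR} needs $m=\mathcal{O}(2^{N/2})$ and therefore stops near $0.074N$.
\end{remark}

\begin{thebibliography}{99}

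\bibitem{AL} A.~Agrachev and A.~Lerario. Systems of quadratic inequalities. \emph{Proc. London Math. Soc.}, 105, 2012.

\bibitem{AG} M.~Arcones and E.~Gin\'e. On decoupling, series expansions, and tail behavior of chaos processes. \emph{J. Theoret. Probab.}, 6, 1993.

\bibitem{Bansal} N.~Bansal. Constructive algorithms for discrepancy minimization. In \emph{FOCS}, 2010.

\bibitem{Bar93} A.~Barvinok. Feasibility testing for systems of real quadratic equations. \emph{Discrete Comput. Geom.}, 10, 1993.

\bibitem{Bar95} A.~Barvinok. Problems of distance geometry and convex properties of quadratic maps. \emph{Discrete Comput. Geom.}, 13, 1995.

\bibitem{Bar14} A.~Barvinok. Convexity of the image of a quadratic map via the relative entropy distance. \emph{Beitr. Algebra Geom.}, 55, 2014.

\bibitem{BR} A.~Barvinok and M.~Rudelson. When a system of real quadratic equations has a solution. \emph{Adv. Math.}, 403, 2022.

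\bibitem{Beck} A.~Beck. \emph{First-Order Methods in Optimization}. SIAM, 2017.

\bibitem{Bienstock} D.~Bienstock. A note on polynomial solvability of the CDT problem. \emph{SIAM J. Optim.}, 26, 2016.

\bibitem{BLuM} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{BLM} J.~Bourgain, J.~Lindenstrauss, and V.~Milman. Approximation of zonoids by zonotopes. \emph{Acta Math.}, 162, 1989.

\bibitem{CRS} F.~E. Curtis, D.~P. Robinson, and M.~Samadi. A trust region algorithm with a worst-case iteration complexity of $\mathcal{O}(\epsilon^{-3/2})$ for nonconvex optimization. \emph{Math. Program.}, 162, 2017.

\bibitem{Dines} L.~L. Dines. On the mapping of quadratic forms. \emph{Bull. Amer. Math. Soc.}, 47, 1941.

\bibitem{GP} D.~Grigoriev and D.~V. Pasechnik. Polynomial-time computing over quadratic maps I: sampling in real algebraic sets. \emph{Comput. Complexity}, 14, 2005.

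\bibitem{LM} S.~Lovett and R.~Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.}, 44, 2015.

\bibitem{LP} F.~Lust-Piquard. In\'egalit\'es de Khintchine dans $C_p$ ($1<p<\infty$). \emph{C. R. Acad. Sci. Paris}, 303, 1986.

\bibitem{MS1} A.~Montanari and E.~Subag. Solving systems of random equations via first and second-order optimization algorithms. arXiv:2306.13326.

\bibitem{MS2} A.~Montanari and E.~Subag. On Smale's 17th problem over the reals. arXiv:2405.01735.

\bibitem{NR} M.~Nouiehed and M.~Razaviyayn. A trust region method for finding second-order stationarity in linearly constrained non-convex optimization. arXiv preprint, 2019.

\bibitem{Pataki} G.~Pataki. On the rank of extreme matrices in semidefinite programs and the multiplicity of optimal eigenvalues. \emph{Math. Oper. Res.}, 23, 1998.

\bibitem{Polyak} B.~T. Polyak. Convexity of quadratic transformations and its use in control and optimization. \emph{J. Optim. Theory Appl.}, 99, 1998.

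\bibitem{SYZ} A.~M.-C. So, Y.~Ye, and J.~Zhang. A unified theorem on SDP rank reduction. \emph{Math. Oper. Res.}, 33, 2008.

\bibitem{Subag} E.~Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.}, 74, 2021.

\bibitem{vH} R.~van Handel. Structured random matrices. In \emph{Convexity and Concentration}, Springer, 2017.

\bibitem{Ver} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\end{thebibliography}

\appendix

\section{Proofs for Sections~\ref{sec:alg} and~\ref{sec:rank}}

Throughout, $C$ denotes an absolute constant that may change from line to line and does not depend on $c_0$. The vectors $\bg,\bg'\in\R^n$ and $\bgamma\in\R^m$ are independent and standard Gaussian. Put
\[
\eta\triangleq\frac{c_0}{\log^2(m+1)},\qquad\ell\triangleq\log\frac m\eta,\qquad\zeta\triangleq\ell\sqrt\eta .
\]
Assumption~\ref{asm} says that $\bS\preceq\eta\bI$. We take $c_0\le1/6$, so that $\eta\le1/e$, $\ell\ge1$ and $\sqrt{\eta\ell}\le\zeta$. Since $\ell\le3\log(m+1)+\log(1/c_0)$,
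\begin{equation}\label{eq:zeta}
\zeta\le\sqrt{c_0}\,\big(3+2\log(1/c_0)\big).
\end{equation}
Thus $\zeta$ can be made smaller than any absolute constant, uniformly in $m$, by the choice of $c_0$. In particular we assume $\zeta\le1$. We will often use the identities
\begin{equation}\label{eq:moments}
\E\,\bJ(\bg)\bJ(\bg)^T=\bS,\qquad\E\,\bJ(\bg)^T\bJ(\bg)=\bI .
\end{equation}

We rely on three standard facts.
\begin{itemize}
\item[(F1)] \textit{Non-commutative Khintchine inequality} \cite{LP,vH}. Let $\bH$ be a symmetric random matrix with centered, jointly Gaussian entries. For every integer $p\ge1$, $\E\tr\bH^{2p}\le(2p-1)^p\tr\big[(\E\bH^2)^p\big]$.
\item[(F2)] \textit{Gaussian concentration} \cite{BLuM}. If $F_1,\dots,F_M$ are $L$-Lipschitz functions on $\R^n$, then $\E\max_jF_j(\bg)\le\max_j\E F_j(\bg)+L\sqrt{2\log M}$.
\item[(F3)] \textit{Sudakov minoration} \cite{Ver}. If $U\subset\R^m$ is finite and its points are at mutual distance at least $\rho$, then $\rho\sqrt{\log|U|}\le C\,\E\max_{\by\in U}\langle\bgamma,\by\rangle$.
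\end{itemize}

\subsection{Proof of Theorem~\ref{thm:conv}}\label{app:conv}

The proof has three parts. Lemmas~\ref{lem:series}--\ref{lem:step} estimate the effect of one Gaussian step. Lemma~\ref{lem:sub} shows that the sub-problem has optimal value zero as long as $\cN$ is small. Lemmas~\ref{lem:accept} and~\ref{lem:invariant} then follow the algorithm.

We begin with a form of (F1) that does not involve the dimension $n$.

\begin{lemma}\label{lem:series}
Let $\bM$ be a rectangular random matrix with centered, jointly Gaussian entries. Suppose that $\|\E\bM\bM^T\|\le\sigma^2$, $\|\E\bM^T\bM\|\le\sigma^2$ and $\E\|\bM\|_F^2\le\sigma^2m/\eta$. Then $\E\|\bM\|\le C\sigma\sqrt\ell$.
\end{lemma}
\begin{proof}
Let $\bH=\left[\begin{smallmatrix}\bzero&\bM\\ \bM^T&\bzero\end{smallmatrix}\right]$. Then $\|\bH\|=\|\bM\|$, $\|\E\bH^2\|\le\sigma^2$ and $\tr\E\bH^2\le2\sigma^2e^\ell$. By (F1), $\E\|\bM\|^{2p}\le2e^\ell(2p)^p\sigma^{2p}$. Take $p=\lceil\ell\rceil\le2\ell$ and apply Jensen's inequality.
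\end{proof}

The matrix $\bA(\bgamma)$ satisfies $\E\bA(\bgamma)^2=\bS$ and $\E\|\bA(\bgamma)\|_F^2=m$. Hence
\begin{equation}\label{eq:w}
w\triangleq\E\|\bA(\bgamma)\|\le C\sqrt{\eta\ell}\le C\zeta .
\end{equation}
The next lemma recalls Gaussian comparison and decoupling \cite{AG}.

\begin{lemma}\label{lem:dec}
Let $\bd,\bd'$ be independent $N(\bzero,\bSigma)$ vectors.
\begin{itemize}
\item[(a)] If $\bSigma\preceq s\bI$ and $F$ is a seminorm, then $\E F(\bd)\le\sqrt s\,\E F(\bg)$, where $\bg$ is standard Gaussian of the same dimension.
\item[(b)] If $Y$ is a symmetric bilinear map with values in a space of matrices, then
\[
\E\|Y(\bd,\bd)-\E Y(\bd,\bd)\|\le2\,\E\|Y(\bd,\bd')\|.
\]
\end{itemize}
\end{lemma}
\begin{proof}
For (a), $\sqrt s\,\bg$ has the law of $\bd$ plus an independent centered vector, so Jensen's inequality applies. For (b), Jensen's inequality bounds the left side by $\E\|Y(\bd,\bd)-Y(\bd',\bd')\|=\E\|Y(\bd+\bd',\bd-\bd')\|$. The pair $(\bd+\bd',\bd-\bd')$ has the law of $\sqrt2(\bd,\bd')$.
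\end{proof}

We now show that $\bJ$ is nearly an isometry at a Gaussian point.

\begin{lemma}\label{lem:J}
If $\zeta$ is below a small absolute constant, then $\E\|\bJ(\bg)^T\bJ(\bg)-\bI\|\le C\zeta$ and $\E\|\bJ(\bg)\|\le2$.
\end{lemma}
\begin{proof}
Let $\bK(\bg)$ be the linear map $\by\mapsto\bA(\by)\bJ(\bg)$ from $\R^m$ to $\R^{n\times m}$, where the latter space carries the Frobenius norm. Its entries are linear in $\bg$. By \eqref{eq:moments},
\[
\E\|\bK(\bg)\by\|_F^2=\tr\big(\bA(\by)\bS\bA(\by)\big)\le\eta\|\by\|^2 .
\]
Hence $\|\E\bK^T\bK\|\le\eta$ and $\E\|\bK\|_F^2\le\eta m$. Next, let $\bW\in\R^{n\times m}$ have columns $\bw_1,\dots,\bw_m$. The $i$-th entry of $\bK(\bg)^T\bW$ is $\sum_j\bw_j^T\bA_i\bA_j\bg$. The block matrix $[\bA_1,\dots,\bA_m]$ has norm $\|\bS\|^{1/2}\le\sqrt\eta$, so
\[
\E\|\bK(\bg)^T\bW\|^2=\sum_i\Big\|\sum_j\bA_j\bA_i\bw_j\Big\|^2\le\eta\sum_{i,j}\|\bA_i\bw_j\|^2=\eta\sum_j\bw_j^T\bS\bw_j\le\eta^2\|\bW\|_F^2 .
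\]
Thus $\|\E\bK\bK^T\|\le\eta$, and Lemma~\ref{lem:series} gives
\begin{equation}\label{eq:K}
\E\|\bK(\bg)\|\le C\sqrt{\eta\ell}.
\end{equation}

Let $\delta\triangleq\E\|\bJ(\bg)^T\bJ(\bg)-\bI\|$, which is finite. Apply Lemma~\ref{lem:dec}(b) to the symmetric part of $\bJ(\bu)^T\bJ(\bv)$. With \eqref{eq:moments}, this gives $\delta\le2\,\E\|\bJ(\bg)^T\bJ(\bg')\|$.

Condition on $\bg$, and put $\bB=\bJ(\bg)$ and $\bM=\bB^T\bJ(\bg')$. Taking expectations over $\bg'$,
\[
\E\bM\bM^T=\bB^T\bS\bB\preceq\eta\|\bB\|^2\bI,\qquad
\E\|\bM\by\|^2=\|\bA(\by)\bB\|_F^2\le\|\bK(\bg)\|^2\|\by\|^2 .
\]
Since $\bM$ is $m\times m$, Lemma~\ref{lem:series} applies with $\sigma=\sqrt\eta\|\bB\|+\|\bK(\bg)\|$. Averaging over $\bg$ and using \eqref{eq:K},
\[
\delta\le C\sqrt\ell\,\big(\sqrt\eta\,\E\|\bJ(\bg)\|+\sqrt{\eta\ell}\big)\le C\zeta\,\big(\E\|\bJ(\bg)\|+1\big).
\]
Finally, $\E\|\bJ(\bg)\|\le\sqrt{1+\delta}\le1+\delta$. So $\delta\le C\zeta(2+\delta)$, and both claims follow when $\zeta$ is small.
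\end{proof}

The next lemma is the main estimate. Its proof is a chaining argument based on Sudakov's inequality, in the manner of the entropy bounds for subspaces of $L_1$ in \cite{BLM}.

\begin{lemma}\label{lem:N}
We have $\E\,\cN(\bg)\le C\zeta$.
\end{lemma}
\begin{proof}
Let $F_{\by}(\bx)\triangleq\|\bA(\by)\bJ(\bx)\|_*$, which is a seminorm in each of $\by$ and $\bx$. Fix $\by$ and write $\bA=\bA(\by)$. The function $\bM\mapsto\tr\bM^{1/2}$ is concave and monotone on positive semidefinite matrices. Therefore, by \eqref{eq:moments},
\begin{equation}\label{eq:mean}
\E F_{\by}(\bg)=\E\tr\big(\bA\bJ(\bg)\bJ(\bg)^T\bA\big)^{1/2}\le\tr(\bA\bS\bA)^{1/2}\le\sqrt\eta\,\|\bA(\by)\|_* .
\end{equation}
Also, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:load},
\begin{equation}\label{eq:lip}
F_{\by}(\bx)\le\|\by\|\,\|\bJ(\bx)\|_F\le\sqrt\eta\,\|\by\|\,\|\bx\| .
\end{equation}
So $F_{\by}$ is Lipschitz with constant $\sqrt\eta\|\by\|$.

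Let $\cT\triangleq\{\by:\|\bA(\by)\|_*\le1\}$, so that $\cN=\max_{\by\in\cT}F_{\by}$. This set lies in the Euclidean unit ball, because $\|\by\|=\|\bA(\by)\|_F$. For $\by\in\cT$,
\[
\langle\bgamma,\by\rangle=\tr\big(\bA(\bgamma)\bA(\by)\big)\le\|\bA(\bgamma)\| .
\]
Let $\cT_0=\{\bzero\}$, and for $j\ge1$ let $\cT_j$ be a maximal $2^{-j}$-separated subset of $\cT$. By (F3), $\log|\cT_j|\le C4^jw^2$. Every $\by\in\cT$ is within distance $2^{-j}$ of some $\pi_j(\by)\in\cT_j$.

Put $j_*\triangleq\lceil\frac12\log_2(m/\eta)\rceil\le2\ell$. For $1\le j\le j_*$, let $\mathcal{D}_j$ be the set of differences $\pi_j(\by)-\pi_{j-1}(\by)$ with $\by\in\cT$. Then $\log|\mathcal{D}_j|\le C4^jw^2$, and every $\bu\in\mathcal{D}_j$ satisfies $\|\bu\|\le3\cdot2^{-j}$ and $\|\bA(\bu)\|_*\le2$. From (F2), \eqref{eq:mean} and \eqref{eq:lip},
\[
\E\max_{\bu\in\mathcal{D}_j}F_{\bu}(\bg)\le2\sqrt\eta+3\sqrt\eta\,2^{-j}\sqrt{2\log|\mathcal{D}_j|}\le2\sqrt\eta+C\sqrt\eta\,w\le C\sqrt\eta,
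\]
where the last inequality uses \eqref{eq:w} and $\zeta\le1$. Now write $\by$ as the sum of its $j_*$ differences and the remainder $\by-\pi_{j_*}(\by)$. The first inequality in \eqref{eq:lip} bounds the contribution of the remainder, and we get
\[
\cN(\bg)\le\sum_{j=1}^{j_*}\max_{\bu\in\mathcal{D}_j}F_{\bu}(\bg)+2^{-j_*}\|\bJ(\bg)\|_F .
\]
Since $\E\|\bJ(\bg)\|_F\le\sqrt m$ and $2^{-j_*}\le\sqrt{\eta/m}$, we conclude that $\E\,\cN(\bg)\le C\ell\sqrt\eta$.
\end{proof}

These estimates carry over to any covariance inside the trust region.

\begin{lemma}\label{lem:step}
Let $\zeta$ be as small as Lemma~\ref{lem:J} requires, and let $\bd\sim N(\bzero,\bSigma)$ with $\bSigma\preceq s\bI$. Then
\[
\E\|\bJ(\bd)\|\le2\sqrt s,\qquad\E\,\cN(\bd)\le C\zeta\sqrt s,\qquad\E\big\|\bA\big(\bq(\bd)-\cA(\bSigma)\big)\big\|\le C\zeta s .
\]
\end{lemma}
\begin{proof}
The first two bounds follow from Lemmas~\ref{lem:dec}(a), \ref{lem:J} and~\ref{lem:N}. For the third, the map $Y(\bu,\bv)=\bA(\bJ(\bu)^T\bv)$ is symmetric and bilinear, and $Y(\bd,\bd)=\bA(\bq(\bd))$ has mean $\bA(\cA(\bSigma))$. By Lemma~\ref{lem:dec}(b), the left side is at most $2\,\E\|\bA(\bJ(\bd)^T\bd')\|$.

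Given $\bd$, the vector $\bJ(\bd)^T\bd'\in\R^m$ is centered Gaussian with covariance at most $s\|\bJ(\bd)\|^2\bI$. Lemma~\ref{lem:dec}(a) therefore bounds the last expression by $2\sqrt s\,w\,\E\|\bJ(\bd)\|\le4ws$. The claim follows from \eqref{eq:w}.
\end{proof}

We can now fix the constant in Assumption~\ref{asm}. Let $C_1\ge1$ be at least as large as the constants in Lemmas~\ref{lem:J} and~\ref{lem:step}. Using \eqref{eq:zeta}, choose $c_0\le1/6$ so small that these lemmas apply and
\begin{equation}\label{eq:small}
C_1\zeta\le2^{-22}.
\end{equation}
The following deterministic lemma shows that enough curvature survives the linear constraints.

\begin{lemma}\label{lem:sub}
Suppose that $\sigma_{min}(\bJ(\bx))\ge1/2$ and $\cN(\bx)\le1/16$. Let $\bt=\frac s2\balpha+\br$ with $\|\bA(\br)\|\le s/4$. Then \eqref{eq:sub} has optimal value zero, and $256n$ steps of projected gradient descent return $\bSigma$ with $\|\cA(\bSigma)-\bt\|\le s/16$.
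\end{lemma}
\begin{proof}
Write $\bJ=\bJ(\bx)$, $\bP=\bP(\bx)$ and $\bPi=\bI-\bP=\bJ(\bJ^T\bJ)^{-1}\bJ^T$. Since $\|\bJ(\bJ^T\bJ)^{-1}\|\le2$, every $\bA\in\cL$ satisfies
\[
\|\bPi\bA\|_*\le2\|\bJ^T\bA\|_*\le2\,\cN(\bx)\|\bA\|_*\le\tfrac18\|\bA\|_* .
\]
From $\bA-\bP\bA\bP=\bPi\bA+\bP\bA\bPi$ we obtain
\begin{equation}\label{eq:survive}
\|\bA-\bP\bA\bP\|_*\le\tfrac14\|\bA\|_* .
\end{equation}
Let $\by\in\R^m$ and $\bA=\bA(\by)$. The maximum of $\langle\by,\cA(\bSigma)\rangle=\tr(\bA\bSigma)$ over $\bzero\preceq\bSigma\preceq s\bP$ is $s$ times the sum of the positive eigenvalues of $\bP\bA\bP$. By \eqref{eq:survive}, this maximum equals
\[
\frac s2\big(\tr(\bP\bA\bP)+\|\bP\bA\bP\|_*\big)\ge\frac s2\tr\bA+\frac s4\|\bA\|_* .
\]
On the other hand,
\[
\langle\by,\bt\rangle=\frac s2\tr\bA+\tr\big(\bA\,\bA(\br)\big)\le\frac s2\tr\bA+\frac s4\|\bA\|_* .
\]
Hence no hyperplane strictly separates $\bt$ from the compact convex set $\{\cA(\bSigma):\bzero\preceq\bSigma\preceq s\bP\}$. It follows that $\bt=\cA(\bSigma^*)$ for some feasible $\bSigma^*$.

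The objective of \eqref{eq:sub} is convex with a $1$-Lipschitz gradient in the Frobenius norm. For such a function, $\nu$ projected gradient steps of unit size from $\bzero$ leave an optimality gap of at most $\|\bSigma^*\|_F^2/(2\nu)$ \cite[Theorem~10.21]{Beck}. As $\|\bSigma^*\|_F^2\le ns^2$, the choice $\nu=256n$ gives $\|\cA(\bSigma)-\bt\|^2\le s^2/256$.
\end{proof}

We turn to the algorithm, and first check that trial steps are accepted often.

\begin{lemma}\label{lem:accept}
Conditionally on the past, each draw in Steps~\ref{step:init} and~\ref{step:accept} of Algorithm~\ref{alg:walk} is accepted with probability at least $1/2$.
\end{lemma}
\begin{proof}
We use Markov's inequality and \eqref{eq:small} throughout. In Step~\ref{step:init}, write the draw as $\sqrt{1-s_1}\,\bg$. The first test fails with probability at most $1/8$. The second test holds if $\|\bJ(\bg)^T\bJ(\bg)-\bI\|\le1/4$, because $\frac34(1-s_1)\ge\frac9{16}$. By Lemma~\ref{lem:J}, it fails with probability at most $4C_1\zeta$. By Lemma~\ref{lem:step} with $s=1$, the third test fails with probability at most $4C_1\zeta/s_1\le1/16$. The sum of these probabilities is below $1/2$.

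In Step~\ref{step:accept} we have $\bSigma_k\preceq s_k\bI$, so each of the first two tests fails with probability at most $1/8$. The algorithm has passed Step~\ref{step:fail}, and therefore
\[
\|\bA(\bt_k-\cA(\bSigma_k))\|\le\|\bt_k-\cA(\bSigma_k)\|\le s_k/16 .
\]
So the third test holds if $\|\bA(\bq(\bd_k)-\cA(\bSigma_k))\|\le s_k/16$. By Lemma~\ref{lem:step}, this fails with probability at most $16C_1\zeta$. Again the sum is below $1/2$.
\end{proof}

The acceptance tests enforce all the hypotheses of Lemma~\ref{lem:sub} except the bound on $\cN$. Note that
\begin{equation}\label{eq:geom}
\sum_{k\ge1}\sqrt{s_k}=\frac{2^{-8}}{1-2^{-1/2}}\le\frac1{64}.
\end{equation}

\begin{lemma}\label{lem:invariant}
Let $\br_k\triangleq(1-s_k)\balpha-\bq(\bx_k)$. Every iterate of LC-WALK satisfies
\[
\sigma_{min}(\bJ(\bx_k))\ge\tfrac12,\qquad\|\bA(\br_k)\|\le\tfrac14s_k,\qquad\bt_k=\tfrac12s_k\balpha+\br_k .
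\]
\end{lemma}
\begin{proof}
The map $\bJ$ is linear, so the acceptance tests and \eqref{eq:geom} give
\[
\sigma_{min}(\bJ(\bx_k))\ge\tfrac34-16\sum_{j\ge1}\sqrt{s_j}\ge\tfrac12 .
\]
The bound on $\br_1$ is tested in Step~\ref{step:init}. For $k\ge1$, the step $\bd_k$ lies in the range of $\bSigma_k$, hence in the range of $\bP(\bx_k)$. By \eqref{eq:additive}, $\br_{k+1}=\bt_k-\bq(\bd_k)$, and Step~\ref{step:accept} ensures that $\|\bA(\br_{k+1})\|\le s_k/8=s_{k+1}/4$. The last identity follows from $s_{k+1}=s_k/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
By Lemma~\ref{lem:accept}, each sampling loop ends almost surely. If the algorithm returns failure at iteration $k$, set $\bd_j=\bzero$ for $j\ge k$.

An accepted step has the law of a Gaussian draw conditioned on an event of probability at least $1/2$. Such conditioning at most doubles the mean of a nonnegative function. Applying Lemma~\ref{lem:step} conditionally on the past, we get $\E\,\cN(\bd_0)\le2C_1\zeta$ and $\E\,\cN(\bd_k)\le2C_1\zeta\sqrt{s_k}$ for $k\ge1$. By \eqref{eq:geom}, \eqref{eq:small} and Markov's inequality,
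\[
\Pr\Big(\sum_{k\ge0}\cN(\bd_k)>\frac1{16}\Big)\le48C_1\zeta\le\frac1{10}.
\]
Consider the complementary event. Since $\cN$ is a seminorm, every iterate satisfies $\cN(\bx_k)\le1/16$. By Lemmas~\ref{lem:invariant} and~\ref{lem:sub}, the test in Step~\ref{step:fail} is never true, so the algorithm produces an infinite sequence.

The bounds $\|\bd_k\|\le\sqrt{8ns_k}$ are summable, and hence $\bx_k$ converges to some $\bx^*$. Letting $k\to\infty$ in Lemma~\ref{lem:invariant} gives $\bA(\balpha-\bq(\bx^*))=\bzero$ and $\sigma_{min}(\bJ(\bx^*))\ge1/2$. The $\bA_i$ are linearly independent, so $\bq(\bx^*)=\balpha$. The event has positive probability, which proves that a solution exists.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rate}}\label{app:rate}

\begin{proof}
We have $\|\balpha\|\le\|\bI\|_F=\sqrt n$. By Lemma~\ref{lem:invariant}, $\|\br_k\|=\|\bA(\br_k)\|_F\le\sqrt n\,s_k/4$. Hence
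\[
\|\bq(\bx_k)-\balpha\|\le s_k\|\balpha\|+\|\br_k\|\le2\sqrt n\,s_k .
\]
Moreover,
\[
\|\bx_k-\bx^*\|\le\sum_{j\ge k}\sqrt{8ns_j}=\frac{\sqrt{8ns_k}}{1-2^{-1/2}}\le10\sqrt{ns_k}.
\]
Both bounds are below $\epsilon$ after $\mathcal{O}(\log(n/\epsilon))$ iterations.

By Lemma~\ref{lem:load}, $m\le\eta n\le n$. So forming $\bP(\bx_k)$, performing one projected gradient step, and drawing and testing one trial step each cost $\mathcal{O}(n^3)$. An iteration uses $256n$ gradient steps and, by Lemma~\ref{lem:accept}, at most two draws in expectation.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:rank} and Corollary~\ref{cor:cond}}\label{app:rank}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $\bA_1,\dots,\bA_{m'}$ be an orthonormal basis of the span of the matrices $\bT^T\bQ_i\bT$, where $1\le m'\le m$. The matrices $R^{-1/2}\,\bI_R\otimes\bA_i$ are orthonormal, and their span has load
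\[
\frac\omega R\le\frac{c_0}{\log^2(m+1)}\le\frac{c_0}{\log^2(m'+1)} .
\]
By Theorem~\ref{thm:conv}, LC-WALK yields vectors $\bu_1,\dots,\bu_R$ with $\sum_j\bu_j^T\bA_i\bu_j=R\tr\bA_i$ for every $i$. Put $\bY=\frac1R\sum_j\bu_j\bu_j^T$. Then $\tr(\bA\bY)=\tr\bA$ for every $\bA$ in the span, and in particular
\[
\tr(\bQ_i\bT\bY\bT^T)=\tr(\bT^T\bQ_i\bT)=\beta_i .
\]
So $\bT\bY\bT^T$ solves \eqref{eq:sdp} and has rank at most $R$. If $R=1$, then $\bx=\bT\bu_1$ solves \eqref{eq:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cond}]
Let $\lambda_{min}$ and $\lambda_{max}$ be the extreme eigenvalues of $\bZ$, and let $\bB_i=\bZ^{1/2}\bA_i\bZ^{1/2}$. The Gram matrix $\boldsymbol{\Gamma}$ of the $\bB_i$ satisfies
\[
\by^T\boldsymbol{\Gamma}\by=\|\bZ^{1/2}\bA(\by)\bZ^{1/2}\|_F^2\ge\lambda_{min}^2\|\by\|^2 .
\]
The matrices $\widehat\bB_i=\sum_j(\boldsymbol{\Gamma}^{-1/2})_{ij}\bB_j$ form an orthonormal basis of the span of the $\bB_i$. For a unit vector $\bv$,
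\[
\sum_i\|\widehat\bB_i\bv\|^2\le\frac1{\lambda_{min}^2}\sum_i\|\bB_i\bv\|^2\le\frac{\lambda_{max}}{\lambda_{min}^2}\,\bv^T\bZ^{1/2}\bS\bZ^{1/2}\bv\le\kappa^2\omega(\cL).
\]
Thus this span has load at most $\kappa^2\omega(\cL)$. The claim follows from Theorem~\ref{thm:rank} with $\bQ_i=\bA_i$, $\beta_i=\tr(\bA_i\bZ)$ and $\bT=\bZ^{1/2}$, for which $R=1$.
\end{proof}

\end{document}
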